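\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rmq}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Embed}{\mathrm{EMBED}_{k\to d}}

\title{\textbf{Embeddability of high dimensional complexes\\ beyond the metastable range}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\v{C}adek, Kr\v{c}\'al and Vok\v{r}\'inek showed that in the metastable range $2d\geq 3k+3$ one can decide in polynomial time whether a $k$-dimensional simplicial complex embeds in $\R^d$. Beyond this range, in codimension at least three, the problem was known to be NP-hard. A published proof of undecidability for most of these dimensions has a gap. We treat all pairs $(k,d)$ with $k\leq d-3$ and $2d<3k+3$. To every integer polynomial we assign a $k$-complex that embeds in $\R^d$ if and only if the polynomial has a rational zero.

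This reduction is unconditional. Together with the negative solution of Hilbert's tenth problem over $\Q$, given in a recent preprint of OpenAI, it shows that for $d\geq 7$ embeddability is decidable exactly in the metastable range.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}\label{s:intro}

This paper studies a question in computational topology. For fixed $k\leq d$, let $\Embed$ be the problem of deciding whether a finite simplicial complex of dimension at most $k$ admits a piecewise linear (PL) embedding in $\R^d$. Matou\v{s}ek, Tancer and Wagner~\cite{MTW} proved that it is undecidable if $d\geq 5$ and $k\geq d-1$, and NP-hard if $d\geq 4$ and $2d<3k+3$. They left open whether the remaining NP-hard cases are decidable. In the \emph{metastable range} $2d\geq 3k+3$ the problem is solvable in polynomial time, by \v{C}adek, Kr\v{c}\'al and Vok\v{r}\'inek~\cite{CKV}.

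Filakovsk\'y, Wagner and Zhechev~\cite{FWZ} stated that $\Embed$ is undecidable for $8\leq d\leq (3k+1)/2$, by a reduction from Hilbert's tenth problem over $\Z$. Their argument needs a complex containing two spheres whose linking number is $\pm1$ in every embedding. A.~Skopenkov found a gap at this point, the linking number being known only to be odd, and restated the claim as a conjecture~\cite[Conjecture~3.2]{Sk}; see also~\cite{KS}. The boundary line $2d=3k+2$, on which codimension three begins with $4$-complexes in $\R^7$, lies outside both the claim and the conjecture.\footnote{For smooth manifolds with boundary, Manin and Weinberger~\cite{MW} proved undecidability in a smaller range of dimensions. Their examples are always PL embeddable.}

Two conventions are needed for the statements. An \emph{almost embedding} of a simplicial complex is a continuous map under which disjoint simplices have disjoint images. A polynomial is given by its list of monomials, with coefficients in binary and exponents in unary. The number of variables is part of the input.

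\begin{thm}\label{t:main}
Let $k\leq d-3$ and $2d<3k+3$. There is a polynomial time algorithm that assigns to every $F\in\Z[X_1,\ldots,X_m]$ a finite $k$-dimensional simplicial complex $K_F$ for which the following are equivalent:
\begin{enumerate}
\item[(a)] $F$ has a zero in $\Q^m$;
\item[(b)] $K_F$ has a PL embedding in $\R^d$;
\item[(c)] $K_F$ has a topological embedding in $\R^d$;
\item[(d)] $K_F$ has an almost embedding in $\R^d$.
\end{enumerate}
\end{thm}

To deduce undecidability we use the following result of OpenAI~\cite{OAI}.
\begin{quote}
\textbf{(H)} \emph{No algorithm decides whether a polynomial with integer coefficients, in an arbitrary number of variables, has a rational zero.}
\end{quote}
At the time of writing \cite{OAI} is a preprint. It has been built upon, for instance in~\cite{Sun}, while Pasten and Vidaux~\cite{PV} describe it as awaiting verification. We have not checked it, and we mark the two statements that depend on it.

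\begin{thm}[using (H)]\label{t:dichotomy}
For $d\geq 7$, the problem $\Embed$ is decidable if and only if $2d\geq 3k+3$. For $d\geq 7$ and $2d<3k+3$, topological embeddability and almost embeddability are undecidable as well.
\end{thm}

Every non-metastable pair of codimension at least three has $d\geq 7$. So Theorem~\ref{t:dichotomy} answers the question of~\cite{MTW} in all codimensions $\geq 3$, and it contains the conjecture of~\cite{Sk}.

The reduction also gives lower bounds that do not need (H). The \emph{refinement complexity} of an embeddable complex is the least number of simplices in a subdivision that embeds linearly on simplices. Freedman and Krushkal~\cite{FK} showed that it can be exponential for $k$-complexes in $\R^{2k}$. Let $\exists\R$ be the complexity class of the existential theory of the reals, which contains NP.

\begin{coro}\label{c:bounds}
Let $k\leq d-3$ and $2d<3k+3$.
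\begin{enumerate}
\item[(a)] $\Embed$ is $\exists\R$-hard.
\item[(b)] For every $n\geq 2$ there is a $k$-complex with $O(n)$ simplices that PL embeds in $\R^d$ and has refinement complexity at least $2^{2^{n-2}}$.
\item[(c)] \emph{(Using (H).)} No computable function of the number of simplices bounds the refinement complexity of all $k$-complexes that PL embed in $\R^d$.
\end{enumerate}
\end{coro}

A heuristic for the equations in the proof comes from Songhafouo Tsopm\'en\'e and Turchin~\cite{ST}. They use the cohomology of configuration spaces to describe spaces of links in $\R^d$ by graphs whose hairs are colored by the components. A graph with $E$ edges, $V$ internal vertices, and hairs on components of dimensions $m_1,\ldots,m_s$ has degree $(d-1)E-dV-\sum m_i$. A single edge of degree zero records a linking number. A tripod on three $k$-dimensional components has degree $2d-3k-3$. Thus the metastable range ends exactly where tripods reach negative degree, and there they should be read as \emph{equations} on linking numbers. The graph-complex is also graded by complexity, which is one for the edge and two for the tripod, so these equations should be homogeneous and quadratic. Homogeneous equations do not distinguish integral from rational solutions, which points to $\Q$ in place of $\Z$.

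The graph-complex serves only as a guide, and our proofs do not quote results of~\cite{ST}. We obtain the tripod equation directly from the Arnold relation. To realize its solutions we place the components in a complement that looks like a wedge of spheres, as in Haefliger's method~\cite{Hae} and in \cite[Section~3]{ST}.

Several other ingredients are borrowed. The complex that forces an odd linking number is due to Segal and Spie\.z~\cite{SS}. Coupling two such complexes by a Whitehead product underlies the examples of \cite{FKT,SSS} and the hardness proofs of \cite{MTW,SkT}. Quadratic equations were encoded by Whitehead products in~\cite{CKMVW}, and this was brought to embeddings in~\cite{FWZ}. The Arnold relation was used as an embedding obstruction for complexes by Arone and Krushkal~\cite{AK}. The appendix of~\cite{Sk} proposes, in the form of conjectures, to repair~\cite{FWZ} by systems with an odd multiplier, and it relates such systems to rational solvability. It also contains the discs that touch a sphere at one point with arbitrary multiplicity.

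Two things are new. The first is that the odd linking numbers never have to be realized or normalized: we use systems that have an integral solution as soon as they have a rational one. The second is the construction of the embeddings by means of handlebodies, which works on the line $2d=3k+2$ as well. The method has its limits. It gives no undecidability statement independent of (H), and we do not address $d\leq 6$.

\vspace{4mm}
\textbf{Outline of the paper.}
\begin{enumerate}
\item[-] In Section~\ref{s:complexes} we associate a complex $K(\B)$ with a system $\B$ of bilinear equations. Theorem~\ref{t:bilinear} gives a necessary and a sufficient condition for its embeddability.
\item[-] In Section~\ref{s:arnold} we derive the necessary condition from the cohomology of the configuration space of three points.
\item[-] In Section~\ref{s:realization} we prove the sufficient condition.
\item[-] In Section~\ref{s:rational} we produce systems for which the two conditions coincide, and we deduce the results above.
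\end{enumerate}

\section{The complexes $K(\B)$}\label{s:complexes}

This section sets up the construction and states the geometric theorem on which everything rests. From now on $k\leq d-3$ and $2d<3k+3$. Put $l=d-k-1$. The two assumptions become
\begin{equation}\label{e:dims}
l\geq 2,\qquad k\geq 2l,\qquad\text{and hence}\qquad d\geq 2l+3.
\end{equation}
Manifolds and homeomorphisms are PL, homology is integral, and $I=[-1,1]$.

Let $f\colon K\to\R^d$ be an almost embedding and let $\Sigma\subset K$ be a subcomplex that is an oriented $k$-sphere. Let $c$ be an $l$-cycle in a subcomplex $L$ disjoint from $\Sigma$. The \emph{linking number} $\lk_f(c,\Sigma)$ is the degree on $c\times\Sigma$ of the Gauss map
\[
L\times\Sigma\to S^{d-1},\qquad (p,q)\mapsto \frac{f(p)-f(q)}{|f(p)-f(q)|}.
\]
It depends only on the class of $c$ in $H_l(L)$. Up to sign, it equals the intersection number of $f(\Sigma)$ with any chain bounded by $f(c)$.

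\subsection{The Segal--Spie\.z complex}

The results of this subsection are essentially \cite[Lemma~1.4]{SS}. We include proofs because we need a specific standard position.

Let $\widehat P$ be the $k$-complex on the vertex set $\{0,1,\ldots,d+2\}$ whose faces are the subsets of size at most $k+1$ not containing $0$, and the subsets of size at most $l+2$ containing $0$. There are $k+l+4$ vertices, so
\begin{equation}\label{e:selfdual}
\text{of two complementary sets of vertices, exactly one is a face.}
\end{equation}
Consider the faces
\[
\alpha=\{0,2,3,\ldots,l+2\},\qquad \beta=\{1,l+4,l+5,\ldots,d+2\},
\]
of dimensions $l+1$ and $k$. Both are maximal. The faces disjoint from $\alpha$ form a $k$-sphere $\Sigma$, the boundary of the simplex on $\beta\cup\{l+3\}$. Likewise the boundary of the simplex on $\alpha\cup\{l+3\}$ is an $(l+1)$-sphere $\Sigma^*\subset\widehat P$ containing $\alpha$.

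\begin{lem}\label{l:standard}
There is a map $\varphi_0\colon\widehat P\to\R^d$, linear on faces, that is injective except for one transversal crossing between the interiors of $\alpha$ and $\beta$.
\end{lem}

\begin{proof}
Let $w_2,\ldots,w_{d+2}$ be the vertices of a $d$-simplex in $\R^d$. Choose interior points $w_0=\sum\mu_jw_j$ and $w_1=\sum\lambda_jw_j$ such that the ratios $\rho_j=\mu_j/\lambda_j$ of their barycentric coordinates strictly increase with $j$. Set $\varphi_0(j)=w_j$. The affine dependencies among these points are
\[
s\,w_0-t\,w_1+\sum_{j\geq 2}(t\lambda_j-s\mu_j)\,w_j=0,\qquad s,t\in\R.
\]
Suppose that two distinct points of $\widehat P$ have the same image. The difference of their barycentric coordinates is a nonzero dependency whose positive and negative supports are faces. After rescaling, $s=0$ or $s=1$.

If $s=0$, or if $s=1$ and $t\leq 0$, then the $d+1$ vertices $j\geq 2$ all lie in the same support, which is too large to be a face. If $s=1$ and $t>0$, the supports are
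\[
\{0\}\cup\{j:\rho_j<t\}\qquad\text{and}\qquad\{1\}\cup\{j:\rho_j>t\}.
\]
They are faces exactly when at most $l+1$ ratios are smaller than $t$ and at most $k$ are larger. There are $k+l+2$ ratios, so $t=\rho_{l+3}$ and the supports are $\alpha$ and $\beta$.

Since $\alpha$ and $\beta$ are maximal, this dependency gives exactly one pair of points with the same image, and they are interior to $\alpha$ and $\beta$. Up to scale it is the only dependency supported on $\alpha\cup\beta$, so the crossing is transversal.
\end{proof}

Choose affine coordinates centered at the double point so that the cube $I^k\times I^{l+1}$ meets $\varphi_0(\widehat P)$ only in $I^k\times 0\subset\varphi_0(\Int\beta)$ and $0\times I^{l+1}\subset\varphi_0(\Int\alpha)$. Let $\alpha_0\subset\alpha$ be the disc corresponding to $0\times I^{l+1}$, and put
\[
P=\widehat P\setminus\Int\alpha_0,\qquad \sigma=\partial\alpha_0.
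\]
Then $\varphi_0$ embeds $P$ in $\R^d$ with
\begin{equation}\label{e:position}
P\cap(I^k\times I^{l+1})=(I^k\times0)\cup\sigma,\qquad \sigma=0\times\partial I^{l+1}.
\end{equation}
Orient $\sigma$ and $\Sigma$. Triangulate $P$ so that $\sigma$ and the intersections of $P$ with the faces of $\widehat P$ are subcomplexes.

\begin{lem}\label{l:odd}
The sphere $\sigma$ is null-homologous in $P$, and $\lk_f(\sigma,\Sigma)$ is odd for every almost embedding $f\colon P\to\R^d$.
\end{lem}

\begin{proof}
The sphere $\sigma$ bounds the disc $\Sigma^*\setminus\Int\alpha_0$, which proves the first claim.

For a PL map $\varphi\colon\widehat P\to\R^d$ in general position, let $v(\varphi)\in\Z/2$ count the crossings between $\varphi(\tau)$ and $\varphi(\tau')$. The count is over all unordered pairs of disjoint faces with $\dim\tau+\dim\tau'=d$. This is van Kampen's invariant, and it does not depend on $\varphi$. Indeed, during a generic homotopy the parity for an individual pair changes only when two disjoint faces $\tau,\tau'$ with dimension sum $d-1$ meet. At such a moment it changes for each pair obtained by adding one vertex to $\tau$ or $\tau'$. Let $p,q$ be the two vertices outside $\tau\cup\tau'$. By~\eqref{e:selfdual}, exactly one of $\tau\cup p$, $\tau'\cup q$ is a face, and exactly one of $\tau\cup q$, $\tau'\cup p$ is a face. So two parities change and $v$ does not. By Lemma~\ref{l:standard}, $v=1$.

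A small perturbation makes $f$ a PL almost embedding in general position and preserves the linking number. Extend it over $\alpha_0$ by a generic cone, and call the result $\varphi$. The only crossings between disjoint faces are those of $\varphi(\alpha_0)$ with $f(\Sigma)$. Hence $\lk_f(\sigma,\Sigma)\equiv v(\varphi)=1\pmod 2$.
\end{proof}

\subsection{Bilinear systems}

For $g\geq1$ let $M_g$ be the oriented connected sum of $g$ copies of $S^l\times S^l$. Let $a_s$ and $b_s$ be the two factors of the $s$th copy. They form a basis of $H_l(M_g)$. If $x,y\in H^l(M_g)$ satisfy $x(b_s)=y(a_s)=0$ for all $s$, then
\begin{equation}\label{e:cup}
\langle x\cup y,[M_g]\rangle=\sum_{s=1}^g x(a_s)\,y(b_s).
\end{equation}

A \emph{bilinear system} $\B$ is a finite list of equations in unknowns $\xi_0,\ldots,\xi_n$, $\eta_0,\ldots,\eta_n$, each of the form
\begin{equation}\label{e:bilinear}
\sum_{s=1}^{g}c_s\,\xi_{i_s}\eta_{j_s}=0,\qquad c_s=\pm1.
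\end{equation}
The complex $K(\B)$ is assembled from the following pieces.
\begin{enumerate}
\item[$\bullet$] Take two disjoint copies $P_1,P_2$ of $P$, with spheres $\Sigma_1,\Sigma_2$. Write $u_0\subset P_1$ and $v_0\subset P_2$ for the copies of $\sigma$.
\item[$\bullet$] For $1\leq i\leq n$ take two $(l+1)$-discs $U_i,V_i$ with oriented boundaries $u_i,v_i$. Glue the centers of $U_1,\ldots,U_n$ to distinct interior points of $\beta\subset P_1$. Glue the centers of $V_1,\ldots,V_n$ to distinct interior points of $\beta\subset P_2$.
\item[$\bullet$] For each equation~\eqref{e:bilinear} take a new copy of $M_g$. For each $s$, attach a cylinder $S^l\times[0,1]$ joining $a_s$ to $u_{i_s}$, and another joining $b_s$ to $v_{j_s}$. Choose the attaching homeomorphisms so that along the cylinders $a_s$ is homologous to $c_su_{i_s}$ and $b_s$ is homologous to $v_{j_s}$.
\end{enumerate}

The PL type of $K(\B)$ does not depend on the points chosen in $\beta$. By~\eqref{e:dims} its dimension is $k$. We triangulate it so that all the named pieces are subcomplexes. For this it suffices to glue fixed triangulations of $P$, a disc, a cylinder and $S^l\times S^l$, after $n$ stellar subdivisions inside each copy of $\beta$. The triangulation is computable in polynomial time. Its size is linear in $n$ plus the number of monomials of $\B$.

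\begin{thm}\label{t:bilinear}
Let $\B$ be a bilinear system.
\begin{enumerate}
\item[(i)] If $f\colon K(\B)\to\R^d$ is an almost embedding, then the integers $\xi_i=\lk_f(u_i,\Sigma_1)$ and $\eta_j=\lk_f(v_j,\Sigma_2)$ solve $\B$, and $\xi_0,\eta_0$ are odd.
\item[(ii)] If $\B$ has an integral solution with $\xi_0=\eta_0=1$, then $K(\B)$ has a PL embedding in $\R^d$.
\end{enumerate}
\end{thm}

\section{Linking numbers and the Arnold relation}\label{s:arnold}

Here we establish Theorem~\ref{t:bilinear}(i). Let $C(3,\R^d)$ be the space of ordered triples of distinct points of $\R^d$. Let $g_{ij}\in H^{d-1}(C(3,\R^d))$ be the pullback of the generator of $H^{d-1}(S^{d-1})$ by the Gauss map of the $i$th and $j$th points. Then $g_{ji}=(-1)^dg_{ij}$, and the Arnold relation holds~\cite{Arn,Coh}:
\begin{equation}\label{e:arnold}
g_{12}g_{23}+g_{23}g_{31}+g_{31}g_{12}=0.
\end{equation}

The next statement is the equation carried by the tripod with colors $M_g,\Sigma_1,\Sigma_2$. In the grading of the introduction this tripod has degree $2d-3-2l-2k=-1$.

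\begin{prop}\label{p:tripod}
Let $f$ be an almost embedding in $\R^d$ of a complex containing $M=M_g$ and two $k$-spheres $\Sigma_1,\Sigma_2$ as pairwise disjoint subcomplexes. Define $x,y\in H^l(M)$ by $x(c)=\lk_f(c,\Sigma_1)$ and $y(c)=\lk_f(c,\Sigma_2)$. Then $x\cup y=0$.
\end{prop}

\begin{proof}
The map $f$ induces $M\times\Sigma_1\times\Sigma_2\to C(3,\R^d)$. We pull back~\eqref{e:arnold}, using $d-1=k+l$.

The pullback of $g_{23}$ comes from $H^{k+l}(\Sigma_1\times\Sigma_2)$, which is zero because $0<l<k$. The pullback of $g_{12}$ comes from
\[
H^{k+l}(M\times\Sigma_1)=H^l(M)\otimes H^k(\Sigma_1),
\]
where we use $k+l>\dim M$. By the definition of linking numbers it is $\pm x\times\omega_1$, with $\omega_i$ the generator of $H^k(\Sigma_i)$. In the same way $g_{31}$ pulls back to $\pm y\times\omega_2$. So~\eqref{e:arnold} becomes $(x\cup y)\times\omega_1\times\omega_2=0$, and therefore $x\cup y=0$.
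\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bilinear}(i)]
The numbers $\xi_0$ and $\eta_0$ are odd by Lemma~\ref{l:odd}. Each $u_i$ bounds in the subcomplex $P_1\cup U_1\cup\cdots\cup U_n$; for $i=0$ this is again Lemma~\ref{l:odd}. That subcomplex is disjoint from $\Sigma_2$, so $\lk_f(u_i,\Sigma_2)=0$. Symmetrically $\lk_f(v_j,\Sigma_1)=0$.

Fix an equation~\eqref{e:bilinear} and its manifold $M_g$, and let $x,y$ be as in Proposition~\ref{p:tripod}. The cylinders are disjoint from $\Sigma_1\cup\Sigma_2$, so
\begin{equation}\label{e:classes}
x(a_s)=c_s\xi_{i_s},\qquad x(b_s)=0,\qquad y(a_s)=0,\qquad y(b_s)=\eta_{j_s}.
\end{equation}
By Proposition~\ref{p:tripod} and~\eqref{e:cup}, $\sum_sc_s\xi_{i_s}\eta_{j_s}=0$.
\end{proof}

\section{Realization of integral solutions}\label{s:realization}

We turn to Theorem~\ref{t:bilinear}(ii). The manifolds $M_g$ are too large for general position, since $2\cdot 2l\geq d$ may hold. The plan is to fill each of them by a handlebody chosen according to the solution. This reduces the problem to embedding polyhedra of dimensions $l$ and $l+1$, where general position applies.

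\subsection{Handlebodies}

Let $H_g$ be the boundary connected sum of $g$ copies of $S^l\times D^{l+1}$.

\begin{lem}\label{l:filling}
Let $x,y\in H^l(M_g)$ satisfy $x(b_s)=y(a_s)=0$ for all $s$, and $x\cup y=0$. Then there is a homeomorphism $M_g\cong\partial H_g$ under which both $x$ and $y$ extend to classes in $H^l(H_g)$.
\end{lem}

\begin{proof}
Let $A$ be the boundary connected sum of $g$ copies of $S^l\times D^l$. Then $M_g$ is the double of $A$. The span of the $a_s$ is the image of $H_l(A)$. The span of the $b_s$ is the kernel of the map $H_l(M_g)\to H_l(A)$ induced by folding. Hence the double $\tilde h$ of any homeomorphism $h$ of $A$ preserves both spans. It follows that $(\tilde h^*x,\tilde h^*y)$ again satisfies the hypotheses, and it is enough to prove the lemma for this pair.

The manifold $A$ is obtained from $D^{2l}$ by attaching $l$-handles along a trivially framed unlink of $g$ spheres of dimension $l-1$. Sliding one handle over another along a standard band gives again a trivially framed unlink. Therefore every elementary transformation $a_s\mapsto a_s\pm a_{s'}$, $s\neq s'$, of $H_l(A)$ is induced by a homeomorphism of $A$.\footnote{This is a simple case of Wall's results on diffeomorphisms of handlebodies~\cite{Wall}.} By the Euclidean algorithm we may thus assume that $x(a_s)=0$ for all $s\geq2$.

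Now~\eqref{e:cup} gives $x(a_1)\,y(b_1)=0$. So every summand $S^l\times S^l$ of $M_g$ has a factor on which $x$ and $y$ both vanish. For $s\geq2$ it is $a_s$, and for $s=1$ it is $a_1$ or $b_1$. Fill each summand by a copy of $S^l\times D^{l+1}$ in which that factor bounds a disc. The boundary connected sum of these fillings is $H_g$. The group $H_l(H_g)$ is the quotient of $H_l(M_g)$ by the filled factors, so $x$ and $y$ extend.
\end{proof}

\begin{lem}\label{l:placing}
Let $W\subset S^d$ be a compact $(l-1)$-connected $d$-dimensional submanifold with $H_l(W)=\Z^2$. Let $x,y$ be as in Lemma~\ref{l:filling}. Then there are a polyhedron $R\subset\Int W$ of dimension $l$, a regular neighborhood $N\subset \Int W$ of $R$, and an embedding $M_g\hookrightarrow\partial N$ for which the induced map $H_l(M_g)\to H_l(W)=\Z^2$ is $(x,y)$. For finitely many such data the neighborhoods $N$ can be chosen pairwise disjoint.
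\end{lem}

\begin{proof}
Extend $(x,y)$ to a homomorphism $H_l(H_g)\to\Z^2$ by Lemma~\ref{l:filling}. By the Hurewicz theorem and general position, the images of the $g$ core spheres of $H_g$ are represented by disjoint embedded $l$-spheres in $\Int W$. Each of them is unknotted in $S^d$~\cite{Zee}, so it has a small neighborhood $S^l\times D^{d-l}$.

Join consecutive spheres by arcs, and let $R$ be the union of the spheres and the arcs. A small regular neighborhood $N$ of $R$ is a boundary connected sum of $g$ copies of $S^l\times D^{d-l}$. Hence there is a homeomorphism $N\cong H_g\times D^{k-l}$ matching the oriented core spheres. The submanifold $\partial H_g\times 0\subset\partial N$ is the required copy of $M_g$.

Since $2l<d$, the polyhedra $R$ for different data can be chosen disjoint. The same is then true of their neighborhoods.
\end{proof}

\subsection{The embedding of $K(\B)$}

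\begin{proof}[Proof of Theorem~\ref{t:bilinear}(ii)]
Let $(\xi,\eta)$ be an integral solution with $\xi_0=\eta_0=1$. It suffices to embed $K(\B)$ in $S^d$.

\emph{Step 1: the complexes $P_1,P_2$ and the discs.} Put $P_1\subset\R^d\subset S^d$ in the position~\eqref{e:position}. Let $J=[-\frac12,\frac12]^{l+1}$ and
\[
W_1=I^k\times(I^{l+1}\setminus\Int J)\cong D^{k+1}\times S^l.
\]
Then $P_1\cap W_1=u_0$. This sphere lies in $\partial W_1$ and generates $H_l(W_1)$.

As $l+1\leq k$, we can choose disjoint flat $(l+1)$-cubes $D_1,\ldots,D_n$ in the interior of $I^k$. Choose PL maps $\partial D_i\to\partial J$ of degree $\xi_i$, where $\partial J$ is oriented like $u_0$. Extend them conically to maps $D_i\to J$, and let $U_i\subset I^k\times J$ be the graph of the $i$th extension.

The discs $U_i$ are embedded and pairwise disjoint. Each meets $P_1$ only at its center, which is an interior point of $\beta$. Each meets $W_1$ only in its boundary $u_i\subset\partial W_1$, and $[u_i]=\xi_i[u_0]$ in $H_l(W_1)$.

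Do the same in a second copy of $S^d$ with $P_2$, the discs $V_j$ and the degrees $\eta_j$, obtaining $W_2$. Form the connected sum of the two copies of $S^d$ along small balls in $\Int W_1$ and $\Int W_2$. The result is a sphere $S^d$ containing the manifold $W=W_1\,\#\,W_2$ and the polyhedron
\[
K_0=P_1\cup P_2\cup\bigcup_i U_i\cup\bigcup_j V_j .
\]
The manifold $W$ is $(l-1)$-connected, and $H_l(W)=\Z^2$ has basis $[u_0],[v_0]$. The intersection $K_0\cap W$ is the union of the spheres $u_i$ and $v_j$. They lie in $\partial W$, and
\begin{equation}\label{e:uv}
[u_i]=(\xi_i,0),\qquad [v_j]=(0,\eta_j),\qquad 0\leq i,j\leq n.
\end{equation}

\emph{Step 2: the manifolds.} For each equation~\eqref{e:bilinear}, define classes $x,y$ on its manifold $M_g$ by~\eqref{e:classes}. The equation is satisfied, so $x\cup y=0$ by~\eqref{e:cup}. Lemma~\ref{l:placing} places these manifolds on the boundaries of disjoint regular neighborhoods $N\subset\Int W$ of $l$-dimensional polyhedra.

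Let $W'$ be $W$ with the interiors of these neighborhoods removed. It is a deformation retract of the complement in $W$ of an $l$-dimensional polyhedron. Since $(l+1)+l<d$, general position shows that $\pi_i(W')\to\pi_i(W)$ is bijective for $i\leq l$. Thus $W'$ is $(l-1)$-connected and $\pi_l(W')=H_l(W)=\Z^2$. Every $M_g$ lies in $\partial W'$.

\emph{Step 3: the cylinders.} By~\eqref{e:classes} and~\eqref{e:uv}, in $\pi_l(W')$ we have
\[
[a_s]=c_s[u_{i_s}],\qquad [b_s]=[v_{j_s}].
\]
So the two attaching maps of every cylinder are homotopic in $W'$.

Let $Y\subset K(\B)$ be the union of the cylinders, and let $Y_0$ be the union of their ends. We have shown that the embedding $Y_0\subset\partial W'$ extends to a map $Y\to W'$. Push $Y\setminus Y_0$ into $\Int W'$ using a collar. By~\eqref{e:dims}, $2\dim Y=2l+2<d$. General position \cite[Chapter~5]{RS} therefore turns this map, without changing it on $Y_0$, into a PL embedding that sends $Y\setminus Y_0$ into $\Int W'$.

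The interior of $W'$ is disjoint from $K_0$ and from all the $M_g$. So the three steps together give a PL embedding of $K(\B)$.
\end{proof}

\section{Rational points}\label{s:rational}

The two conditions in Theorem~\ref{t:bilinear} are different for a general system. We now exhibit enough systems for which they agree, and we prove the results of the introduction.

\subsection{From polynomials to bilinear systems}

Call a system in unknowns $t_1,\ldots,t_n$ \emph{elementary} if each of its equations has the form $t_i+t_j=t_h$ or $t_it_j=t_h$. Here the indices range over $0,\ldots,n$, and $t_0$ stands for $1$. Its \emph{bilinearization} consists of the respective equations
\[
\xi_i\eta_0+\xi_j\eta_0-\xi_h\eta_0=0,\qquad \xi_i\eta_j-\xi_h\eta_0=0,
\]
together with $\xi_i\eta_0-\xi_0\eta_i=0$ for $1\leq i\leq n$.

An integral solution $t$ of the elementary system gives the solution $\xi_i=\eta_i=t_i$ of the bilinearization, with $\xi_0=\eta_0=1$. Conversely, an integral solution of the bilinearization with $\xi_0\eta_0\neq0$ gives the rational solution
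\begin{equation}\label{e:ratio}
t_i=\xi_i/\xi_0=\eta_i/\eta_0 .
\end{equation}

\begin{lem}\label{l:arith}
From $F\in\Z[X_1,\ldots,X_m]$ one can compute in polynomial time a bilinear system $\B_F$ with the following properties.
\begin{enumerate}
\item[(a)] If $F$ has a rational zero, then $\B_F$ has an integral solution with $\xi_0=\eta_0=1$.
\item[(b)] If $\B_F$ has an integral solution with $\xi_0\eta_0\neq 0$, then $F$ has a rational zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\widetilde F(X_0,\ldots,X_m)$ be the homogenization of $F$, and consider the system
\begin{equation}\label{e:lagrange}
\widetilde F(X_0,\ldots,X_m)=0,\qquad X_0=1+Z_1^2+Z_2^2+Z_3^2+Z_4^2.
\end{equation}
Suppose $F$ has a rational zero. Write it with a common denominator $X_0\geq1$. By Lagrange's four squares theorem, \eqref{e:lagrange} then has an \emph{integral} solution. On the other hand, any \emph{rational} solution of~\eqref{e:lagrange} has $X_0\geq1$, so $(X_1/X_0,\ldots,X_m/X_0)$ is a zero of $F$.

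Write each equation of~\eqref{e:lagrange} as an equality of two nonzero polynomials with nonnegative coefficients. Each side is computed from $1$ and the variables by polynomially many additions and multiplications. Introduce a new unknown for every intermediate result, and express an equality $t_i=t_h$ as $t_it_0=t_h$. This gives an elementary system whose solutions correspond to those of~\eqref{e:lagrange}, both over $\Z$ and over $\Q$. Let $\B_F$ be its bilinearization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Set $K_F=K(\B_F)$. The implication (a)$\Rightarrow$(b) follows from Lemma~\ref{l:arith}(a) and Theorem~\ref{t:bilinear}(ii). The implications (b)$\Rightarrow$(c)$\Rightarrow$(d) are clear. Finally, (d)$\Rightarrow$(a) follows from Theorem~\ref{t:bilinear}(i) and Lemma~\ref{l:arith}(b), because odd numbers are nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dichotomy}]
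For $2d\geq 3k+3$ the problem is decidable by~\cite{CKV}. Let $d\geq7$, and let $k_0=\lceil(2d-2)/3\rceil$ be the least integer with $2d<3k_0+3$. Then $k_0\leq d-3$, so Theorem~\ref{t:main} applies to $(k_0,d)$. The complexes $K_F$ are admissible inputs for every $k\geq k_0$. An algorithm for any of the three kinds of embeddability would therefore contradict~(H).
\end{proof}

\begin{rmq}
One may require $K_F$ to be $(d-k-2)$-connected, and in particular simply connected. Attach to $K_F$ the cone over its $(l-1)$-skeleton, which makes it $(l-1)$-connected. A PL embedding of $K_F$ extends conically from a generic apex, because an $(l-1)$-simplex and a $k$-simplex span an affine subspace of dimension at most $d-1$. An almost embedding of the larger complex restricts to one of $K_F$.
\end{rmq}

\subsection{Lower bounds}

Suppose that an embedding $f$ of $K(\B)$ is linear on a subdivision with $\nu$ simplices. Then
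\begin{equation}\label{e:size}
|\xi_i|\leq \nu^2\qquad\text{and}\qquad|\eta_j|\leq \nu^2
\end{equation}
for the linking numbers of Theorem~\ref{t:bilinear}(i). To see this, move the vertices slightly into general position and span $f(u_i)$ by a generic cone. The cone has at most $\nu$ simplices of dimension $l+1$. Each of them meets each of the at most $\nu$ top simplices of $f(\Sigma_1)$ in at most one point. The same argument applies to $v_j$ and $\Sigma_2$.

\begin{proof}[Proof of Corollary~\ref{c:bounds}]
(a) Deciding whether a system of strict inequalities $F_1>0,\ldots,F_r>0$ with integer coefficients has a real solution is $\exists\R$-complete~\cite{SSt}. The solution set is open, so it is nonempty exactly when it has a rational point. A rational number is positive exactly when it is the inverse of a sum of four rational squares. So the system is solvable if and only if
\[
\sum_{j=1}^r\Bigl(F_j\cdot(Z_{j1}^2+Z_{j2}^2+Z_{j3}^2+Z_{j4}^2)-1\Bigr)^2
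\]
has a rational zero. Now apply Theorem~\ref{t:main}.

(b) Let $\B$ be the bilinearization of the elementary system
\[
t_0+t_0=t_1,\qquad t_it_i=t_{i+1}\quad(1\leq i<n).
\]
Its only solution is integral and has $t_n=2^{2^{n-1}}$. The complex $K(\B)$ has $O(n)$ simplices, and it embeds by Theorem~\ref{t:bilinear}(ii). By Theorem~\ref{t:bilinear}(i) and~\eqref{e:ratio}, every embedding has $|\xi_n|=|\xi_0|\,t_n\geq 2^{2^{n-1}}$. Then~\eqref{e:size} gives $\nu\geq2^{2^{n-2}}$.

(c) Suppose there were a computable bound, and let $\nu$ be its value for $K_F$. If $F$ has a rational zero, then $K_F$ embeds, and so $\B_F$ has an integral solution satisfying~\eqref{e:size} with $\xi_0\eta_0\neq0$. The converse holds by Lemma~\ref{l:arith}(b). A finite search would thus decide whether $F$ has a rational zero, contradicting~(H).
\end{proof}

\end{document}
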